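\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\bM}{\mathbf M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\rbar}{\overline r}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\JH}{\mathrm{JH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\len}{\operatorname{length}}

\title{Diagrams in the mod $p$ cohomology of $U(3)$ arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

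\begin{document}
\maketitle

\begin{abstract}
We show that the diagram of a mod $p$ Hecke eigenspace on a definite unitary group in three variables is determined, up to a multiplicity, by the local Galois representations at $p$. We assume that $p$ is unramified, that the local representations are generic, and that a Taylor--Wiles hypothesis holds. Wild ramification and non-minimal level are allowed. This extends to $\GL_3$ a theorem of Dotto and Le on Shimura curves. It follows from a stronger statement: the entire patched module at first congruence level, with its Hecke operators, is a direct sum of copies of one purely local module. The same argument strengthens the theorem of Dotto and Le for $\GL_2$.
\end{abstract}

\section{Introduction.}

Let $L$ be a finite unramified extension of $\Q_p$, and let $\F$ be a large finite field of characteristic $p$. Suppose that $\rhobar:G_L\to\GL_n(\F)$ is a local component of a modular representation $\rbar$. The $\rbar$-eigenspace in the mod $p$ automorphic forms of infinite level at $p$ is a smooth representation $\pi(\rbar)$ of $G=\GL_n(L)$. It is expected to depend only on $\rhobar$, up to a multiplicity. See \cite{BHHKMSS} for a recent discussion of this question when $n=2$.

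\paragraph{}
A first approximation to a smooth representation $\pi$, which still involves the whole of $G$, is its \emph{diagram} $\cD(\pi)$. By this we mean the equivariant coefficient system $Y\mapsto\pi^{U_Y}$ on the Bruhat--Tits building, where $U_Y$ is the pro-$p$ radical of the parahoric subgroup of the facet $Y$. Let $K=\GL_n(\cO_L)$, let $K_1$ be its first congruence subgroup, and put $\Gamma=K/K_1$. Since $G$ is transitive on vertices, $\cD(\pi)$ amounts to the $\Gamma$-representation $\pi^{K_1}$ together with the maps
\begin{equation}\label{eq:diagram}
g:\pi^{U_Y}\to\pi^{U_{gY}}\qquad\text{($g\in G$, with $Y$ and $gY$ in the star of the vertex fixed by $K$).}
\end{equation}
For $n=2$ this is the diagram of Breuil and Pa\v{s}k\=unas \cite{BP}.

\begin{thm}[{\cite[Theorem 1.2]{DL}}]\label{thm:DL}
Let $n=2$, and let $\pi(\rbar)$ come from a Shimura curve of minimal level. If $\rhobar$ is generic and $\rbar$ satisfies a Taylor--Wiles hypothesis, then $\cD(\pi(\rbar))$ depends only on $\rhobar$.
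\end{thm}

This was extended to higher multiplicity in \cite[\S3.4]{BHHMS}, and the constants of the diagram were computed for non-semisimple $\rhobar$ in \cite{Wang}. For $n=3$, the Serre weights and the lattices in individual tame types were determined in \cite{Lattice,Wild}. The closest earlier result is that of Le, Le Hung and Morra \cite{K1}. They show that the $\Gamma$-representation $\pi(\rbar)^{K_1}$ is local when $\rhobar$ is \emph{tamely} ramified and the level is minimal. Their theorem does not concern the maps \eqref{eq:diagram}. They leave open the wildly ramified case, and also the local characterization of the patched modules of projective $\Gamma$-modules. Our first main result is the following (see Theorem \ref{thm:global}).

\begin{thm}\label{thm:A}
Let $n=3$, and let $\pi(\rbar)$ come from a definite unitary group as in \S\ref{sec:global}. If $\rhobar$ is generic, then
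\[
\cD(\pi(\rbar))\cong\cD(\rhobar)^{\oplus d}
\]
for some $d\ge1$ and a diagram $\cD(\rhobar)$ that depends only on $\rhobar$. The same holds for the invariants under $K_1$, and under a pro-$p$ Iwahori subgroup, as modules over the corresponding Hecke algebras.
\end{thm}

\paragraph{}
Theorem \ref{thm:A} is the fibre at the closed point of a statement over the framed deformation ring $R$ of $\rhobar$. Our second main result combines Theorems \ref{thm:unique} and \ref{thm:hecke}.

\begin{thm}\label{thm:B}
Let $n=3$ and let $\rhobar$ be generic. There is an $R[\Gamma]$-module $\bM(\rhobar)$ such that every arithmetic module $M_\infty$ of rank $d$ over $R_\infty=R[[x_1,\dots,x_h]]$ satisfies
\[
(M_\infty)_{K_1}\cong\bM(\rhobar)^{\oplus d}\otimes_RR_\infty .
\]
The isomorphism respects all Hecke operators between compact inductions of lattices in representations of $\Gamma$.
\end{thm}

The module $\bM(\rhobar)$ is characterized by the local conditions of Definition \ref{def:tame}. So Theorem \ref{thm:B} answers both questions left open in \cite{K1}. For $n=2$ the same argument gives a new proof of the axiomatic form of Theorem \ref{thm:DL}, and upgrades it from the closed fibre to the whole family (Theorem \ref{thm:GL2}).

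\begin{rk}
We do not prove that $\pi(\rbar)$ itself is local, and we give no analogue of the tensor induction theorem of \cite{DL}. We also prove nothing for $n\ge4$. There, generic tame types have repeated Jordan--H\"older factors, and our argument requires that they do not.
\end{rk}

\paragraph{}
Dotto and Le reduce Theorem \ref{thm:DL} to a finite list of scalars. This is possible because $\pi(\rbar)^{K_1}$ is multiplicity free in their setting, which fails for $n=3$ \cite{K1}. We never describe the diagram. After inverting $p$, every Hecke operator acts through $R[\Gamma][1/p]$ by the interpolation of local Langlands in \cite{CEGGPS}. It is therefore enough to construct an isomorphism of $R_\infty[\Gamma]$-modules.

We construct it one tame type at a time, starting from the analogue of the central type of \cite{DL} and moving outwards. At each step an isomorphism has to be lifted across the congruences between the new type and all the earlier ones. The key point, Proposition \ref{pp:cong}, is that these congruences are fully visible on a single lattice, whose patched module is free by \cite{Wild}. Its proof is a count. Paths in the extension graph give lower bounds for the congruences, and the self-duality of the group algebra forces every one of these bounds to be sharp. No multitype deformation ring needs to be computed.

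Two further techniques are borrowed. Gluing patched modules along fibre products is used in \cite{Le,K1}. Comparing the patched modules of two lattices at the generic points of the special fibre comes from the work on Breuil's lattice conjecture \cite{EGS,Lattice}.

\subsection{Notation and conventions.}
From now on $n=3$, except in \S\ref{sec:GL2}. We allow $L=\prod_vL_v$ to be a finite product of unramified extensions of $\Q_p$, and then $\rhobar=(\rhobar_v)_v$. Put $f=[L:\Q_p]$, $\cO=W(\F)$, $E=\cO[1/p]$ and $A=\cO[\Gamma]$. Let $J$ be the set of the $f$ homomorphisms $L\to E$. We enlarge $\F$ whenever convenient.

Our normalizations are those of \cite{Wild}. We call $\rhobar$ \emph{generic} if its semisimplification is $15$-generic in the sense of that paper, and we assume this throughout. Let $R$ be the completed tensor product of the framed deformation rings of the $\rhobar_v$. For a tame inertial type $\tau$, let $R^\tau$ be its potentially crystalline quotient of type $\tau$ and weight $(2,1,0)$. Let $\sigma(\tau)$ be the corresponding representation of $\Gamma$, and let $\JH(\tau)$ be the set of Jordan--H\"older factors of its reduction. We write $R_\infty=R[[x_1,\dots,x_h]]$ and $R^\tau_\infty=R^\tau\otimes_RR_\infty$, and $\fm$ for the maximal ideal of $R_\infty$.

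\section{Preliminaries in representation theory.}\label{sec:rep}

\subsection{Serre weights and tame types.}\label{sec:weights}
Let $X$ be the weight lattice of $\mathrm{SL}_3$, viewed as the vertex set of the tiling of the plane by equilateral triangles. We identify a triangle $t$ with its three vertices. Let $\hat t$ be the union of $t$ and the three points obtained by reflecting a vertex of $t$ in the opposite side.

Form a bipartite graph with a \emph{lower} vertex $\omega_0$ and an \emph{upper} vertex $\omega_1$ for each $\omega\in X$. Join $\omega_0$ to $\nu_1$ when $\omega$ and $\nu$ are equal or neighbours. Put
\[
\Sigma(t)=\{\omega_1:\omega\in t\}\cup\{\omega_0:\omega\in\hat t\,\},\qquad
\Sigma^*(t)=\{\omega_0:\omega\in t\}\cup\{\omega_1:\omega\in\hat t\,\}.
\]
Write $\delta$ for the graph distance. Two distinct vertices of $\Sigma(t)$ of the same kind are at distance $2$. Two vertices $\omega_1,\nu_0\in\Sigma(t)$ are at distance $3$ if $\nu$ is the reflection of $\omega$, and at distance $1$ otherwise. These distances are realized by paths inside $\Sigma(t)$.

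Fix a lowest alcove presentation of $\rhobar^{\mathrm{ss}}$. The extension graph of \cite[\S2]{Lattice} then labels the Serre weights near $\rhobar$ by $J$-tuples $\sigma=(\sigma_j)$ of vertices of our graph. It labels the tame types near $\rhobar$ by $J$-tuples $\tau=(t_j)$ of triangles. In these terms
\[
\JH(\tau)=\prod_j\Sigma(t_j),
\]
and all multiplicities are one \cite[Proposition 2.1.1]{Wild}. We put $\delta(\sigma,\kappa)=\sum_j\delta(\sigma_j,\kappa_j)$, and call two weights \emph{adjacent} if they are at distance $1$.

Let $W$ be the set of weights $\sigma$ such that $\rhobar$ lies on the component $\mathcal C_\sigma$ of the Emerton--Gee stack. Put $W(\tau)=W\cap\JH(\tau)$, and let $\cT$ be the finite set of types with $W(\tau)\neq\emptyset$. These types are $13$-generic. By Jantzen's formula \cite{Jantzen}, the character of the projective cover of a weight in $W$ is a sum of generic Deligne--Lusztig characters. Hence \emph{every irreducible $E[\Gamma]$-module whose reduction contains a weight of $W$ is $\sigma(\tau)$ for some $\tau\in\cT$.}

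\subsection{Lattices in tame types.}
For each weight $\sigma$, fix an idempotent $e_\sigma\in A$ such that $Ae_\sigma$ is the projective cover of $\sigma$. For $\tau\in\cT$, let $A_\tau$ be the image of $A$ in $\End(\sigma(\tau))$. If $\sigma\in\JH(\tau)$, then $\Lambda_\tau^\sigma=A_\tau e_\sigma$ is the lattice in $\sigma(\tau)$ with cosocle $\sigma$.

For $\sigma,\kappa\in\JH(\tau)$, the $\cO$-module $e_\sigma A_\tau e_\kappa=\Hom_\Gamma(\Lambda^\sigma_\tau,\Lambda_\tau^\kappa)$ is free of rank one. Fix a generator $g_{\sigma\kappa}$, that is, a saturated inclusion. We write $\doteq$ for equality up to a unit of $\cO$.

\begin{thm}[{\cite[Theorem 4.1.9]{Lattice}}]\label{thm:lattices}
Let $\tau\in\cT$ and $\sigma,\kappa\in\JH(\tau)$.
\begin{enumerate}
\item We have $g_{\sigma\kappa}g_{\kappa\sigma}\doteq p^{\delta(\sigma,\kappa)}e_\sigma$.
\item If $\sigma$ and $\kappa$ are adjacent, then $\Lambda_\tau^\kappa/p$ surjects onto the unique nonsplit extension of $\F[\Gamma]$-modules with submodule $\sigma$ and quotient $\kappa$.
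\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:product}
For $\sigma,\alpha,\kappa\in\JH(\tau)$ we have $g_{\sigma\alpha}g_{\alpha\kappa}\doteq p^mg_{\sigma\kappa}$, where
\[
2m=\delta(\sigma,\alpha)+\delta(\alpha,\kappa)-\delta(\sigma,\kappa).
\]
\end{lemma}
\begin{proof}
Define $m,m'\ge0$ by $g_{\sigma\alpha}g_{\alpha\kappa}\doteq p^mg_{\sigma\kappa}$ and $g_{\kappa\alpha}g_{\alpha\sigma}\doteq p^{m'}g_{\kappa\sigma}$. Multiplying these gives $m+m'=\delta(\sigma,\alpha)+\delta(\alpha,\kappa)-\delta(\sigma,\kappa)$. So the lemma holds if $\alpha$ lies on a geodesic from $\sigma$ to $\kappa$.

In particular $g_{\sigma\alpha}$ is a product of generators along the edges of a geodesic. By induction we may then assume that $\sigma$ and $\alpha$ are adjacent. As the graph is bipartite, the only remaining case is that $\sigma$ lies on a geodesic from $\alpha$ to $\kappa$. In that case $g_{\sigma\alpha}g_{\alpha\kappa}\doteq g_{\sigma\alpha}g_{\alpha\sigma}g_{\sigma\kappa}\doteq pg_{\sigma\kappa}$.
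\end{proof}

\subsection{Self-duality.}
For $\sigma\in W$, let $\cT_\sigma$ be the set of types containing $\sigma$. An element $a\in e_\sigma Ae_\sigma$ acts on the line $e_\sigma\sigma(\tau)$ by a scalar $a_\tau$. This embeds $e_\sigma Ae_\sigma$ in $\cO^{\cT_\sigma}$ with finite index.

\begin{lemma}\label{lem:dual}
The colength of $e_\sigma Ae_\sigma$ in $\cO^{\cT_\sigma}$ is $\frac32f|\cT_\sigma|$. If $a\in e_\sigma Ae_\sigma$ has only one nonzero coordinate, then that coordinate is divisible by $p^{3f}$.
\end{lemma}
\begin{proof}
Let $\mathrm{tr}:A\to\cO$ be the coefficient of the identity. The pairing $\mathrm{tr}(ab)$ is perfect on $A$, hence on $e_\sigma Ae_\sigma$. On this subring,
\[
\mathrm{tr}(a)=\sum_{\tau\in\cT_\sigma}\frac{\dim\sigma(\tau)}{|\Gamma|}\,a_\tau .
\]
Each coefficient has valuation $-3f$, because $\dim\sigma(\tau)$ is prime to $p$. This gives the second claim. It also shows that the dual lattice of $\cO^{\cT_\sigma}$ is $p^{3f}\cO^{\cT_\sigma}$. The self-dual lattice $e_\sigma Ae_\sigma$ lies halfway between the two.
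\end{proof}

\section{Galois deformation rings and congruences between types.}\label{sec:def}

\subsection{Local models.}
The points of the affine flag variety of $\GL_3$ are periodic lattice chains in $\F((v))^3$, and we regard them as chambers of the building. Identify $X$ with the vertices of the standard apartment by sending $\omega$ to the lattice $\mathcal L_\omega=v^\omega\F[[v]]^3$. By genericity, the three coordinates of each $\omega$ that we meet are distinct modulo $p$.

The monodromy condition of \cite{Models} says that the chain is stable under $v^2\,d/dv$. The components $C(\omega_0)$ and $C(\omega_1)$ of the local models are obtained by imposing it on translated Schubert cells and taking closures. Explicitly, $C(\omega_0)$ is the flag variety of chambers containing $\omega$. The variety $C(\omega_1)$ is the closure of the set of stable chambers which do not contain $\omega$, but have an edge that forms a chamber with $\omega$.

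\begin{thm}[{\cite[\S\S3--4]{Wild}, building on \cite{Models}}]\label{thm:models}
There are chambers $(y_j)_{j\in J}$ with the following properties.
\begin{enumerate}
\item A weight $\sigma$ lies in $W$ if and only if $y_j\in C(\sigma_j)$ for all $j$. In that case, $\mathcal C_\sigma$ at $\rhobar$ is smoothly equivalent to $\prod_jC(\sigma_j)$ at $(y_j)$.
\item For $\tau=(t_j)\in\cT$, the $j$-th component of the shape of $\rhobar$ with respect to $\tau$ has length equal to the gallery distance from $y_j$ to $t_j$.
\item For $\tau\in\cT$, the ring $R^\tau$ is a normal Cohen--Macaulay domain. The scheme $\operatorname{Spec}R^\tau/p$ is reduced, and is the union of the pullbacks of the $\mathcal C_\sigma$ with $\sigma\in W(\tau)$.
\end{enumerate}
\end{thm}

An edge forming a chamber with $\omega$ is a chain $\mathcal L_\omega\supset\mathcal L_1\supset\mathcal L_2\supset v\mathcal L_\omega$. It is given by a flag $\langle e\rangle\subset\ker\xi$ in $\mathcal L_\omega/v\mathcal L_\omega$. Let $D$ be the operator $v\,d/dv$ on this space. It is diagonal with distinct eigenvalues.

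\begin{lemma}\label{lem:upper}
The variety $C(\omega_1)$ consists of all chambers containing an edge as above with $\xi(De)=0$. It is smooth.
\end{lemma}
\begin{proof}
The lattices $\mathcal L_1$ and $\mathcal L_2$ are stable, since $v^2\,d/dv$ maps $\mathcal L_\omega$ into $v\mathcal L_\omega$. A third vertex other than $\omega$ has the form $\mathcal L_1+\F v^{-1}\tilde e$, where $\tilde e\in\mathcal L_2$ lifts $e$. The vector $v^2\frac d{dv}(v^{-1}\tilde e)$ lies in $\mathcal L_\omega$ and reduces to $De-e$. So the third vertex is stable exactly when $\xi(De)=0$.

Thus $C(\omega_1)$ is a $\mathbf P^1$-bundle over the surface $\xi(e)=\xi(De)=0$ in $\mathbf P^2\times\mathbf P^2$. At a singular point of this surface, $e$ and $\xi$ would be eigenvectors of $D$ with the same eigenvalue. This contradicts $\xi(e)=0$.
\end{proof}

It follows that for $\sigma\in W$ the pullback of $\mathcal C_\sigma$ is cut out by a prime $\fp_\sigma$ of $R$, and that $R/\fp_\sigma$ is regular. We use the same symbol for $\fp_\sigma R_\infty$. If $\sigma\in W(\tau)$, then $(R^\tau_\infty)_{\fp_\sigma}$ is a discrete valuation ring with uniformizer $p$.

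\subsection{Modular Serre weights.}
Fix $j$ and write $y=y_j$. Let $W_j$ be the set of vertices $\sigma$ of our graph with $y\in C(\sigma)$, so that $W=\prod_jW_j$. Put $W_j(t)=W_j\cap\Sigma(t)$.

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item There is a triangle $t_0$ with $W_j\subset\Sigma^*(t_0)$.
\item If $y$ contains two distinct vertices $\omega,\nu\in X$, then $\omega_1,\nu_1\in W_j$.
\item Each nonempty set $W_j(t)$ is a connected subgraph.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The closure of the orbit of $y$ under the diagonal torus contains a fixed point, which is a triangle $t_0$. It lies on every component through $y$. By Lemma \ref{lem:upper}, the components through $t_0$ are indexed by $\Sigma^*(t_0)$.

(2) In the flag that $y$ defines at $\omega$, either $e$ or $\xi$ is an eigenvector of $D$. Hence $\xi(De)=0$. The same applies to $\nu$.

(3) Suppose first that $\omega_0,\nu_0\in W_j(t)$ are distinct. Then $\omega$ and $\nu$ lie in $y$, so they are neighbours. No two points of $\hat t\setminus t$ are neighbours, so we may assume $\omega\in t$. By (2), $\omega_1\in W_j(t)$, and it is adjacent to both.

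Suppose next that $\omega_1,\nu_1\in W_j(t)$ are distinct. Let $\omega',\nu'$ be the vertices of $y$ of the same types as $\omega,\nu$. Then $\omega,\nu',\omega',\nu$ is a closed walk in the link of the third vertex of $y$. This link is the incidence graph of a projective plane, and has no $4$-cycle. So we may assume $\omega=\omega'$. Then $\omega_0\in W_j(t)$, and it is adjacent to both.

Finally suppose that $\omega_1,\nu_0\in W_j(t)$ are not adjacent. Then $\nu$ is the reflection of $\omega$ in a side of $t$. That side is the only edge of the building forming a chamber with both $\omega$ and $\nu$, so $y$ contains it. A vertex $\mu$ of that side gives $\mu_0\in W_j(t)$. It is adjacent to $\omega_1$, and is connected to $\nu_0$ by the first case.
\end{proof}

\begin{defn}
A vertex $\kappa\in W_j(t)$ is \emph{good} for $t$ if it is upper, or if $y_j$ contains no side of $t$. A weight $\kappa\in W(\tau)$ is \emph{good} for $\tau=(t_j)$ if each $\kappa_j$ is good for $t_j$.
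\end{defn}

\begin{lemma}\label{lem:edge}
If $\sigma,\kappa\in W$ are adjacent, there is $\tau'\in\cT$ containing both, for which $\kappa$ is good.
\end{lemma}
\begin{proof}
We choose each triangle separately. If $\kappa_j$ is upper, any triangle $t$ with $\sigma_j,\kappa_j\in\Sigma(t)$ will do. Suppose $\kappa_j=\omega_0$. If $\sigma_j\neq\kappa_j$, write $\sigma_j=\nu_1$, and otherwise put $\nu=\omega$. At least four triangles $t$ satisfy $\nu\in t$ and $\omega\in\hat t$. At most three triangles through $\nu$ have a side in $y_j$, so one of the four has none.
\end{proof}

\subsection{Ordering the types.}
Keep $j$ fixed, choose $t_0$ as in Lemma \ref{lem:W}, and let $\ell(t)$ be the gallery distance from $t_0$ to $t$.

\begin{pp}\label{pp:order}
For each triangle $t$ with $W_j(t)\neq\emptyset$, one can choose $\alpha,\beta\in\Sigma(t)$ and a good $\kappa\in W_j(t)$ with the following properties. Put
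\[
m_t(\sigma)=3-\tfrac12\big(\delta(\sigma,\alpha)+\delta(\alpha,\beta)+\delta(\beta,\sigma)\big).
\]
\begin{enumerate}
\item[(a)] If $t'\neq t$ and $\alpha,\beta\in\Sigma(t')$, then $\ell(t')<\ell(t)$.
\item[(b)] For $\sigma\in W_j$, the average of $m_t(\sigma)$ over the triangles with $\sigma\in\Sigma(t)$ is $3/2$.
\item[(c)] For $\sigma\in W_j(t)$, we have $\delta(\sigma,\alpha)=\delta(\sigma,\kappa)+\delta(\kappa,\alpha)$.
\end{enumerate}
\end{pp}
\begin{proof}
Appendix \ref{sec:app} lists pairs $(\alpha,\beta)$ and verifies (a) and (b). It remains to choose $\kappa$. Call $\omega_1$ \emph{inner} if $\omega\in t_0$. If $W_j(t)$ contains an inner vertex, the table allows us to take it as $\alpha$. Then $\kappa=\alpha$ is upper, hence good, and (c) is trivial.

Suppose that $W_j(t)$ contains no inner vertex. By the table, it contains at most one upper vertex. If it contained two lower vertices $\omega_0,\nu_0$, then $\omega,\nu\in t_0$, and the proof of Lemma \ref{lem:W}(3) would put $\omega_1$ or $\nu_1$ in $W_j(t)$. So it contains at most one lower vertex. In particular $y_j$ contains no side of $t$, and every element of $W_j(t)$ is good.

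By Lemma \ref{lem:W}(3), $W_j(t)$ is now a point or an edge. Take $\kappa$ to be its element closest to $\alpha$. Then (c) holds because the graph is bipartite.
\end{proof}

Make these choices for all $j$. Each $\tau=(t_j)\in\cT$ then has weights $\alpha,\beta\in\JH(\tau)$ and a good weight $\kappa=\kappa(\tau)$. Order $\cT$ totally, so that $\sum_j\ell(t_j)$ is nondecreasing. Let $A_{<\tau}$ and $A_{\le\tau}$ be the images of $A$ in the products of the $\End(\sigma(\tau'))$ over $\tau'<\tau$ and $\tau'\le\tau$. Let $C_\tau$ be the quotient of $A_\tau$ by the image of $\ker(A\to A_{<\tau})$. This is a finite ring, and
\begin{equation}\label{eq:fibre}
A_{\le\tau}=A_{<\tau}\times_{C_\tau}A_\tau .
\end{equation}

\begin{pp}\label{pp:cong}
Let $\tau\in\cT$, $\kappa=\kappa(\tau)$ and $\sigma\in W(\tau)$. Then right multiplication by $g_{\sigma\kappa}$ is a bijection $e_\sigma C_\tau e_\sigma\to e_\sigma C_\tau e_\kappa$.
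\end{pp}
\begin{proof}
The map is surjective, so we compare lengths. Put $m_\tau(\sigma)=\sum_jm_{t_j}(\sigma_j)$.

Let $a\in e_\sigma Ae_\kappa$ act as zero on all types before $\tau$, and have image $p^ig_{\sigma\kappa}$ in $A_\tau$. Let $b\in e_\kappa Ae_\alpha Ae_\beta Ae_\sigma$ lift $g_{\kappa\alpha}g_{\alpha\beta}g_{\beta\sigma}$. Then $b$ acts as zero on any type that does not contain both $\alpha$ and $\beta$. By (a), this includes all types after $\tau$. So $ab\in e_\sigma Ae_\sigma$ has only one nonzero coordinate. By Lemma \ref{lem:product} and (c), its valuation is
\[
i+\tfrac12\big(\delta(\sigma,\kappa)+\delta(\kappa,\alpha)+\delta(\alpha,\beta)+\delta(\beta,\sigma)\big)=i+3f-m_\tau(\sigma).
\]
Lemma \ref{lem:dual} gives $i\ge m_\tau(\sigma)$. Hence
\begin{equation}\label{eq:ineq}
\len(e_\sigma C_\tau e_\sigma)\ \ge\ \len(e_\sigma C_\tau e_\kappa)\ \ge\ m_\tau(\sigma).
\end{equation}

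Now fix $\sigma$ and sum over $\tau\in\cT_\sigma$. The left side of \eqref{eq:ineq} is the least valuation of $a_\tau$, for $a\in e_\sigma Ae_\sigma$ with all earlier coordinates zero. Its sum is therefore the colength of $e_\sigma Ae_\sigma$ in $\cO^{\cT_\sigma}$, which is $\frac32f|\cT_\sigma|$ by Lemma \ref{lem:dual}. By (b), the right side has the same sum. So all the inequalities \eqref{eq:ineq} are equalities.
\end{proof}

\section{Diagrams and patching.}\label{sec:patching}

\subsection{Tame modules.}
For a right $R_\infty[\Gamma]$-module $M$ and a finitely generated left $A$-module $V$, put $M(V)=M\otimes_AV$. A map $\phi:M'\to M$ induces maps $\phi(V)$.

\begin{defn}\label{def:tame}
A \emph{tame module of rank $d\geq1$} over $R_\infty$ is a finitely generated right $R_\infty[\Gamma]$-module $M$ such that:
\begin{enumerate}
\item the functor $V\mapsto M(V)$ is exact;
\item $M(\sigma)=0$ for every weight $\sigma\notin W$;
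\item for $\tau\in\cT$ and every lattice $\Lambda\subset\sigma(\tau)$, $M(\Lambda)$ is a maximal Cohen--Macaulay $R_\infty^\tau$-module of rank $d$.
\end{enumerate}
\end{defn}

By (2) and Nakayama's lemma, $M$ kills the lattices in all other irreducible $E[\Gamma]$-modules. In particular $M=M(A_{\le\tau})$ when $\tau$ is the last element of $\cT$.

\begin{lemma}\label{lem:weights}
If $\sigma\in W$, then $M(\sigma)$ is free of rank $d$ over $R_\infty/\fp_\sigma$. In particular, $M(V)_{\fp_\sigma}=0$ whenever $V$ has finite length and $e_\sigma V=0$.
\end{lemma}
\begin{proof}
Let $\kappa\in W$ and let $\Lambda$ be a lattice in an irreducible $E[\Gamma]$-module. By Theorem \ref{thm:models}(3), the length of $M(\Lambda/p)_{\fp_\kappa}$ is $d\,[\Lambda/p:\kappa]$. The classes of the $\Lambda/p$ generate the Grothendieck group of $\F[\Gamma]$. So $M(\sigma)_{\fp_\kappa}$ has length $d$ if $\sigma=\kappa$, and is zero otherwise.

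Write $\sigma=\Lambda/\Lambda'$ for two lattices in a type $\tau$. Then $M(\sigma)=M(\Lambda)/M(\Lambda')$ has depth at least $\dim R^\tau_\infty-1$. It is thus maximal Cohen--Macaulay over the reduced ring $R_\infty^\tau/p$, and its only associated prime is $\fp_\sigma$. Hence it is maximal Cohen--Macaulay of rank $d$ over the regular ring $R_\infty/\fp_\sigma$, and so it is free.
\end{proof}

The following is the main input from the literature.

\begin{thm}[\cite{Models,Wild}]\label{thm:cyclic}
For some $h$, there is a tame module $M^0$ of rank one such that $M^0(\Lambda_\tau^\kappa)$ is free over $R_\infty^\tau$ whenever $\kappa$ is good for $\tau$.
\end{thm}

A minimal patching functor for $\rhobar$ is constructed in \cite[\S6.2]{Models}, by applying the method of \cite{CEGGPS} to a globalization. Its weights are determined in \cite[\S\S5.1--5.2]{Wild}. Freeness is the cyclicity theorem of \cite[\S5.3]{Wild}, which for tame $\rhobar$ is \cite[Theorem 5.1.1]{Lattice}. The hypothesis there is that $\kappa_j$ be upper whenever the $j$-th component of the shape has length at most one. By Theorem \ref{thm:models}(2), this says that $\kappa$ is good.

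Put $\bM=\bM(\rhobar)=M^0/(x_1,\dots,x_h)$. The $x_i$ form a regular sequence on $M^0(\Lambda)$ for each lattice in a type. By Lemma \ref{lem:weights}, they do so on $M^0(V)$ for each $V$ of finite length. Hence $V\mapsto\bM(V)$ is exact on modules of finite length, and therefore, by $p$-adic completeness, on all finitely generated modules. So $\bM$ is a tame module of rank one over $R$, and it inherits the freeness in Theorem \ref{thm:cyclic}.

\begin{thm}\label{thm:unique}
Every tame module $M$ of rank $d$ over $R_\infty$ is isomorphic to $\bM^{\oplus d}\otimes_RR_\infty$. In particular, $\bM$ is the unique tame module of rank one over $R$.
\end{thm}

For the proof, put $N=\bM^{\oplus d}\otimes_RR_\infty$. This is a tame module of rank $d$.

\subsection{A single type.}

\begin{lemma}\label{lem:extend}
Let $\Lambda\subset\sigma(\tau)$ be a lattice. Every $R_\infty$-linear map $N(\Lambda)\to M(\Lambda)$ is induced by an $R_\infty[\Gamma]$-linear map $N(A_\tau)\to M(A_\tau)$.
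\end{lemma}
\begin{proof}
After inverting $p$ this is Morita equivalence. As a left module, $A_\tau$ is a direct sum of lattices in $\sigma(\tau)$. So we must show that the given map carries $N(\Lambda')$ into $M(\Lambda')$ for every lattice $\Lambda'$. The module $M(\Lambda')$ is reflexive over the normal domain $R^\tau_\infty$, so we can check this at primes of height one. It is clear at those not containing $p$.

At $\fp_\sigma$, define $m$ by $e_\sigma\Lambda'=p^me_\sigma\Lambda$. Both $\Lambda'$ and $p^m\Lambda$ contain the lattice generated by $e_\sigma\Lambda'$, with quotients killed by $e_\sigma$. By Lemma \ref{lem:weights},
\[
M(\Lambda')_{\fp_\sigma}=p^mM(\Lambda)_{\fp_\sigma}.
\]
The same formula holds for $N$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:propagate}
Let $\phi:N(A_\tau)\to M(A_\tau)$ be $R_\infty[\Gamma]$-linear. If $\phi(\sigma)$ is bijective for one $\sigma\in W(\tau)$, then $\phi$ is bijective.
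\end{lemma}
\begin{proof}
Let $\kappa\in W(\tau)$ be adjacent to $\sigma$. Let $V$ be the nonsplit extension with submodule $\sigma$ and quotient $\kappa$. By Theorem \ref{thm:lattices}(2), it is an $A_\tau$-module. It is also a quotient of $\Lambda_{\tau'}^\kappa$, for $\tau'$ as in Lemma \ref{lem:edge}. So $\bM(V)$ is cyclic, with a generator $u$ say.

The submodule $\bM(\sigma)$ is cyclic, and the quotient $\bM(\kappa)$ is $R/\fp_\kappa$. Hence $\bM(\sigma)$ is generated by $zu$ for some $z\in\fp_\kappa$. Now $z$ kills $M(\kappa)$, so multiplication by $z$ maps $M(V)$ into $M(\sigma)$. It therefore induces a map
\[
\theta_M:M(\kappa)/\fm\to M(\sigma)/\fm .
\]
Define $\theta_N$ in the same way. It is bijective by the choice of $z$. Modulo $\fm$ we have $\theta_M\circ\phi(\kappa)=\phi(\sigma)\circ\theta_N$, and all four spaces have dimension $d$. So $\phi(\kappa)$ is bijective modulo $\fm$. By Lemma \ref{lem:weights} it is bijective.

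The graph $W(\tau)$ is connected by Lemma \ref{lem:W}(3). So $\phi$ is bijective on every weight, and hence modulo $p$. Its source and target are finitely generated and $p$-torsion free, so $\phi$ is bijective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}.}
We construct isomorphisms $N(A_{\le\tau})\to M(A_{\le\tau})$ by induction on $\tau$. Suppose that we have an isomorphism $N(A_{<\tau})\to M(A_{<\tau})$; for the first type both sides are zero. Write $C=C_\tau$, $\kappa=\kappa(\tau)$ and $\Lambda=\Lambda^\kappa_\tau$. Let $\bar\phi:N(C)\to M(C)$ be the induced isomorphism. By \eqref{eq:fibre} and exactness, it suffices to lift $\bar\phi$ to an isomorphism $N(A_\tau)\to M(A_\tau)$.

Since $\kappa$ is good, $N(\Lambda)$ is free over $R_\infty^\tau$. If $Ce_\kappa\ne0$, lift the restriction $N(Ce_\kappa)\to M(Ce_\kappa)$ of $\bar\phi$ to a map $N(\Lambda)\to M(\Lambda)$. If $Ce_\kappa=0$, lift instead any isomorphism $N(\kappa)\to M(\kappa)$. By Lemma \ref{lem:extend} we obtain
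\[
\phi:N(A_\tau)\to M(A_\tau).
\]
In both cases $\phi(\kappa)$ is bijective. So $\phi$ is an isomorphism, by Lemma \ref{lem:propagate}.

It remains to show that $\psi=\phi(C)-\bar\phi$ is zero. This map is $R_\infty[\Gamma]$-linear, and it vanishes on $N(Ce_\kappa)$. By Lemma \ref{lem:weights}, the associated primes of $M(C)$ are among the $\fp_\sigma$ with $\sigma\in W(\tau)$. It is thus enough to show that $\psi$ vanishes after localizing at each such $\fp=\fp_\sigma$.

Consider right multiplication by $g_{\sigma\kappa}$, as a map $Ce_\sigma\to Ce_\kappa$. By Proposition \ref{pp:cong}, its kernel and cokernel are killed by $e_\sigma$. It therefore induces an isomorphism $M(Ce_\sigma)_\fp\to M(Ce_\kappa)_\fp$. As $\psi$ commutes with right multiplication by $g_{\sigma\kappa}$, it vanishes on $N(Ce_\sigma)_\fp$.

Finally, $e_\sigma$ kills $C/Ce_\sigma C$. So $N(Ce_\sigma)_\fp$ generates $N(C)_\fp$ under the action of $\Gamma$, and $\psi_\fp=0$. This completes the induction. At the last type we obtain $N\cong M$. \qed

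\subsection{Hecke operators.}
Let $\mathcal H$ be the category whose objects are the finitely generated $\cO$-free $A$-modules, with morphisms
\[
\mathcal H(V,V')=\Hom_G(\ind_K^GV,\ind_K^GV').
\]
For $\tau\in\cT$, let $\eta_\tau:\End_G(\ind_K^G\sigma(\tau))\to R^\tau[1/p]$ be the map of \cite[Theorem 4.1]{CEGGPS} that interpolates the local Langlands correspondence.

Let $M_\infty$ be a finitely generated right $R_\infty[[K]]$-module with a compatible $R_\infty$-linear action of $G$, and put $M=(M_\infty)_{K_1}$. The Pontryagin dual of $M(V)$ is $\Hom_G(\ind_K^GV,M_\infty^\vee)$. So $V\mapsto M(V)$ is a functor on $\mathcal H$.

\begin{defn}
We call $M_\infty$ an \emph{arithmetic module of rank $d$} if $M$ is a tame module of rank $d$ and, for each $\tau\in\cT$, the Hecke algebra of $\sigma(\tau)$ acts on $M(\sigma(\tau))$ through $\eta_\tau$.
\end{defn}

\begin{thm}\label{thm:hecke}
Let $M_\infty$ be an arithmetic module of rank $d$. Then $V\mapsto\bM(V)$ extends to a functor on $\mathcal H$, in a way that depends only on $\rhobar$. Any isomorphism $M\cong\bM^{\oplus d}\otimes_RR_\infty$ of $R_\infty[\Gamma]$-modules is an isomorphism of functors on $\mathcal H$. Consequently
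\[
\cD(M_\infty^\vee[\fm])\cong\cD(\rhobar)^{\oplus d}
\]
for a diagram $\cD(\rhobar)$ depending only on $\rhobar$.
\end{thm}
\begin{proof}
Let $T\in\mathcal H(V,V')$. Decompose $V[1/p]$ and $V'[1/p]$ into irreducibles, so that $T$ becomes a matrix of maps $\ind_K^GU\to\ind_K^GU'$. Only the entries with $U=\sigma(\tau)$ and $U'=\sigma(\tau')$, for $\tau,\tau'\in\cT$, contribute to the action on $M$. If $\tau\neq\tau'$ the entry is zero, because the two inductions lie in different Bernstein components \cite[Theorem 3.7]{CEGGPS}. If $\tau=\tau'$, the entry acts through $\eta_\tau$.

So $T:M(V)[1/p]\to M(V')[1/p]$ is given by a matrix with entries in the rings $R^\tau[1/p]$, and this matrix does not depend on $M_\infty$. The same matrix defines a map $\bM(V)[1/p]\to\bM(V')[1/p]$. Any $R_\infty[\Gamma]$-linear isomorphism $M\cong\bM^{\oplus d}\otimes_RR_\infty$ intertwines the two. The modules $M(V)$ are $p$-torsion free and $R\to R_\infty$ is faithfully flat. It follows that $T$ maps $\bM(V)$ into $\bM(V')$. This proves the first two claims.

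Let $\pi=M_\infty^\vee[\fm]$. For $K_1\subset U\subset K$, the space $\pi^U$ is dual to $M(\cO[K/U])/\fm$. The maps \eqref{eq:diagram} are induced by morphisms of $\mathcal H$, since $\ind_K^G\cO[K/U]=\ind_U^G\cO$. So is the action of the Hecke algebra of $U$. We define $\cD(\rhobar)$ by applying the same recipe to $\bM$.
\end{proof}

\begin{rk}
The completed tensor product of the modules $\bM(\rhobar_v)$ is a tame module of rank one. By uniqueness it is $\bM(\rhobar)$. Hence $\cD(\rhobar)$ is the external tensor product of the $\cD(\rhobar_v)$.
\end{rk}

\subsection{The case of $\GL_2$.}\label{sec:GL2}

\begin{thm}\label{thm:GL2}
Let $n=2$, let $L$ be a field, and let $\rhobar$ be generic in the sense of \cite{DL}. Let $M_\infty$ and $M'_\infty$ be minimal modules with an arithmetic action in the sense of \cite[\S4.2]{DL}. Assume that they are modules over the same ring $R_\infty$, with coefficients $W(\F)$ and with or without fixed determinant. Then their $K_1$-coinvariants are isomorphic $R_\infty[\Gamma]$-modules, compatibly with all morphisms of $\mathcal H$.
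\end{thm}
\begin{proof}
We list the inputs that replace those used above. The graph is now $\mathbf Z$, the triangles become segments $t=\{i,i+1\}$ with $\Sigma(t)=t$, and $W_j$ is $\{0\}$ or $\{0,1\}$ \cite[\S\S2.4, 3.3]{DL}. The constant $3$ in Lemma \ref{lem:dual} and Propositions \ref{pp:order} and \ref{pp:cong} becomes $1$.

Theorem \ref{thm:lattices} is replaced by \cite[Theorems 5.1.1 and 5.2.4]{EGS} and \cite[Corollary 5.6]{BP}. The properties of $R^\tau$ and the regularity of $R/\fp_\sigma$ follow from \cite[Theorem 7.2.1]{EGS}. Both modules are tame of rank one by \cite[Theorem 9.1.1]{EGS}. By \cite[Theorem 10.1.1]{EGS}, either of them can serve as $M^0$, with every weight declared good.

For Proposition \ref{pp:order}, give $\{0,1\}$ length $0$ and take $(\kappa,\alpha,\beta)=(0,0,1)$. Give $\{-1,0\}$ and $\{1,2\}$ length $1$, and take $\kappa=\alpha=\beta$ equal to $0$ and $1$ respectively. Each $\sigma\in W_j$ lies on two segments, where $m_t(\sigma)$ takes the values $0$ and $1$. So (a), (b) and (c) hold. The proofs of Proposition \ref{pp:cong} and Theorems \ref{thm:unique} and \ref{thm:hecke} now apply unchanged.
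\end{proof}

\section{Global applications.}\label{sec:global}

Let $F/F^+$ be a CM extension that is unramified at all finite places. Assume that $p$ is unramified in $F$, and that the places of $F^+$ above $p$ split in $F$. Let $H/F^+$ be a unitary group in three variables that splits over $F$, is compact at infinity, and is quasi-split at all finite places. Choosing a place $\tilde v$ of $F$ above each $v\mid p$ identifies $H(F^+\otimes\Q_p)$ with $G=\GL_3(L)$, where $L=\prod_{v\mid p}F_{\tilde v}$.

Let $S$ be a finite set of places $w\nmid p$ that split in $F$. Let $U^p=\prod_{w\nmid p}U_w$ be a sufficiently small level. We take $U_w$ hyperspecial for $w\notin S$, and any open subgroup of $\GL_3(\cO_{F_{\tilde w}})$ for $w\in S$. Write $S(U,\cO)$ for the algebraic automorphic forms of level $U$ on $H$.

Let $\rbar:G_F\to\GL_3(\F)$ correspond to a maximal ideal $\fm_{\rbar}$ of the algebra of Hecke operators at the good split places. Put
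\[
\pi(\rbar)=\varinjlim_{U_p}S(U^pU_p,\F)[\fm_{\rbar}],\qquad \rhobar=(\rbar|_{G_{F_{\tilde v}}})_{v\mid p}.
\]
We assume that:
\begin{enumerate}
\item $\pi(\rbar)\neq0$, and $\rhobar$ is generic;
\item $\rbar(G_{F(\zeta_p)})$ is adequate, and $\zeta_p\notin\overline F^{\ker\mathrm{ad}\,\rbar}$;
\item $H^2(G_{F_{\tilde w}},\mathrm{ad}\,\rbar)=0$ for all $w\in S$.
\end{enumerate}
Let $\mathbf T$ be the Hecke algebra acting faithfully on $S(U^pK_1,\cO)_{\fm_{\rbar}}$. Restricting the $\mathbf T$-valued Galois representation to the places above $p$ gives a map $R\to\mathbf T$.

\begin{thm}\label{thm:global}
There is $d\ge1$ such that
\[
\Hom_\cO\big(S(U^pK_1,\cO)_{\fm_{\rbar}},\cO\big)\cong\bM(\rhobar)^{\oplus d}\otimes_R\mathbf T,
\]
compatibly with $\mathbf T$ and with the Hecke algebra of $K_1$ in $G$. Moreover $\cD(\pi(\rbar))\cong\cD(\rhobar)^{\oplus d}$.
\end{thm}
\begin{proof}
Apply the patching construction of \cite[\S2]{CEGGPS}, with infinite level at all places above $p$ and unrestricted deformation rings at $S$. By (3) these rings are formally smooth, so $R_\infty$ is a power series ring over $R$. We obtain a module $M_\infty$, projective over $\cO[[K]]$, with $M_\infty^\vee[\fm]=\pi(\rbar)$. Put $M=(M_\infty)_{K_1}$. Then $M\otimes_{R_\infty}\mathbf T$ is the left side of the displayed formula.

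The Cohen--Macaulay property and the compatibility with $\eta_\tau$ are proved in \cite[Lemmas 4.17, 4.18 and Theorem 4.19]{CEGGPS}. By \cite[\S5.2]{Wild}, $M(\sigma)\neq0$ exactly when $\sigma\in W$. To see that $M_\infty$ is arithmetic, it remains to check that the rank of $M(\sigma(\tau))$ does not depend on $\tau\in\cT$.

This module is nonzero, and locally free over the connected regular scheme $\operatorname{Spec}R_\infty^\tau[1/p]$. We can therefore compute its rank at the point of an automorphic representation $\Pi$. By multiplicity one \cite{Labesse}, the rank is $\prod_{w\in S}\dim\Pi_w^{U_w}$.

Each $\Pi_w$ is generic, and so is irreducibly induced from an essentially square-integrable representation. Its restriction to $\GL_3(\cO_{F_{\tilde w}})$ thus depends only on the inertial type and the monodromy operator of its parameter. These are constant on the smooth connected generic fibre of the deformation ring at $w$ \cite[Lemma 1.3.4]{BLGGT}. So the rank is a constant $d$, and Theorems \ref{thm:unique} and \ref{thm:hecke} apply.
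\end{proof}

\appendix
\section{Explicit formulas for the ordering of types.}\label{sec:app}

Choose coordinates on $X$ in which the neighbours of the origin are $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Let $t_0=\{a,b,c\}$, with $a=(0,0)$, $b=(1,0)$ and $c=(0,1)$. The reflected vertices are $a'=(1,1)$, $b'=(-1,1)$ and $c'=(1,-1)$.

There are $25$ triangles $t$ for which $\Sigma(t)$ meets $\Sigma^*(t_0)$. The table lists their orbits under the symmetry group $S_3$ of $t_0$, with the size of each orbit in the second column. The column $m_t$ gives the values at the vertices in the preceding column. The last column gives the lengths of all $t'$ with $\alpha,\beta\in\Sigma(t')$, and exponents there denote repetition.
\[
\begin{array}{c|c|l|l|l|l|l}
\ell&\#&t&\Sigma(t)\cap\Sigma^*(t_0)&m_t&\alpha,\beta&\ell(t')\\\hline
0&1&a,b,c&a_1,b_1,c_1,a_0,b_0,c_0&0,0,0,0,0,0&a_1,a'_0&0\\
1&3&a,b,c'&a_1,b_1,a_0,b_0,c_0,c'_1&1,1,1,1,1,0&a_1,b_1&0,1\\
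2&6&a,c',(0,-1)&a_1,b_0,a_0,c'_1&2,2,1,1&a_1,b_0&0,1^2,2\\
3&3&a,(0,-1),(-1,0)&a_1,a_0&3,2&a_1,a_1&0,1^2,2^2,3\\
3&6&c',(0,-1),(1,-2)&c'_1,a_0&2,2&c'_1,a_0&1,2^2,3\\
4&3&c',(1,-2),(2,-2)&c'_1&3&c'_1,c'_1&1,2^2,3^2,4\\
4&3&(0,-1),(-1,0),(-1,-1)&a_0&3&a_0,a_0&0,1^3,2^4,3^3,4
\end{array}
\]
In the first two rows, one may move $(\alpha,\beta)$ by the stabilizer of $t$ without changing $m_t$. So any inner vertex of $\Sigma(t)$ can serve as $\alpha$.

The last column proves Proposition \ref{pp:order}(a). For (b), by symmetry it suffices to consider $a_1$, $c'_1$ and $a_0$. Each of $a_1$ and $c'_1$ lies in six sets $\Sigma(t)$, and the values of $m_t$ are $0,1,1,2,2,3$, with sum $9$. The vertex $a_0$ lies in twelve. Reading down the table, its values are
\[
0;\quad 1,1,1;\quad 2,2,1,1;\quad 2;\quad 2,2;\quad 3,
\]
with sum $18$. In each case the average is $3/2$.

\end{document}
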